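\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Corollary}[Th]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}[Th]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\ul}[1]{\underline{#1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Dc}{\Delta^{\circ}}
\newcommand{\eR}{\mathsf{e}_R}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Ai}{Ai}
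\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Singular sets for energy critical NLS]{Type II blow up on arbitrary continua and at infinity for the energy-critical\\ Nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a type II singularity of the focusing energy-critical NLS in dimension $d=3$ or $d=4$ need not be located at a point. We construct solutions, bounded in $H^1(\R^d)$, of the form
\[
u(t,x)=e^{i\alpha(t)}\lambda(t)^{\frac{d-2}{2}}W\big(\lambda(t)(x-x(t))\big)+u^*(x)+o_{\dot H^1}(1),\qquad t\to T^-,
\]
where $W$ is the ground state, $u^*$ is a small Schwartz function and the center $x(t)$ follows a prescribed curve, possibly of infinite length. Consequently, a nonempty compact set is the singular set of a one-bubble solution if and only if it is connected. The bubble can also escape to spatial infinity in finite time. In dimension $d=4$ these appear to be the first finite time type II blow up solutions.
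\end{abstract}

\maketitle
\tableofcontents

\section{Introduction \& Notation}

This article concerns the location of the singularities of the focusing energy-critical Schr\"odinger equation
\begin{equation}\tag{NLS}\label{NLS}
i\partial_tu=-\Delta u-|u|^{p-1}u,\qquad p=\tfrac{d+2}{d-2},\qquad u(0)=u_0\in\dot H^1(\R^d),
\end{equation}
in dimensions $d=3$ (quintic) and $d=4$ (cubic). No symmetry is assumed.

\emph{Local wellposedness}. By Cazenave--Weissler \cite{CW}, see also \cite{KM}, each $u_0$ launches a unique maximal solution with locally finite Strichartz norms. It conserves the energy
\[
E(u)=\int \tfrac12|\nabla u|^2-\tfrac1{p+1}|u|^{p+1}\,dx,
\]
and also the mass if $u_0\in L^2$. The ground states are the stationary solutions $e^{i\alpha}W_\lambda(\cdot-x_0)$, where
\[
W(x)=\Big(1+\frac{|x|^2}{d(d-2)}\Big)^{-\frac{d-2}2},\qquad W_\lambda(x)=\lambda^{\frac{d-2}2}W(\lambda x).
\]

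\emph{The singular set}. A solution with maximal time $T<\infty$ is a \emph{type II blow up} if it stays bounded in $\dot H^1$. We call $x_0\in\R^d$ regular if $u(t)$ converges in $H^1(B)$ as $t\to T^-$ for some open ball $B\ni x_0$. The \emph{singular set} $\Sigma(u)$ consists of all other points. We say that $u$ is a \emph{one-bubble solution} if
\begin{equation}\label{form}
u(t)=e^{i\alpha(t)}W_{\lambda(t)}(\cdot-x(t))+u^*+o_{\dot H^1}(1),\qquad t\to T^-,
\end{equation}
with $u^*\in\dot H^1$, continuous parameters, and $\lambda(t)\to\infty$. The first such solutions were constructed by Schmid \cite{S} in $d=3$. They are radial, so that $\Sigma(u)=\{0\}$.

For the energy-critical wave equation, the singular set of every type II blow up is finite and nonempty \cite{DKM}. This fact is the starting point of the description of blow up by bubbles in \cite{DJKM}. We show that for \eqref{NLS} both assertions fail, already for one bubble and for energies arbitrarily close to $E(W)$. For $x\in\R^d$ write $\ul x=(x_1,x_2)$. Our main result is the following.

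\begin{Th}\label{main}
Let $d\in\{3,4\}$. Let $\gamma:[0,\infty)\to\R^d$ be a smooth curve such that $\ul\gamma$ and the first three derivatives of $\gamma$ are bounded. Then for every $\epsilon_0>0$ there exist $T>0$, a function $u^*\in\cS(\R^d)$ with $\|u^*\|_{H^1}\le\epsilon_0$, and a solution $u\in C([0,T),H^1(\R^d))$ of \eqref{NLS} of the form \eqref{form} with
\begin{align*}
x(t)&=\gamma\Big(\log\frac1{T-t}\Big)+o(1),\\
\log\lambda(t)&=\frac{3}{d-2}(T-t)^{-\frac23}+O(|\log(T-t)|)
\end{align*}
as $t\to T^-$. Further $u(t)\to u^*$ in $L^2$, $E(u)=E(W)+E(u^*)$, and
\[
\sup_{0\le t<T}\big(\|u(t)\|_{H^1}+\||x|u(t)\|_{L^2}\big)<\infty .
\]
\end{Th}

\begin{Rem}
To our knowledge, no finite time type II blow up was known for \eqref{NLS} in dimension $d=4$. There the theorem is new even for constant $\gamma$.
\end{Rem}

Theorem \ref{main} determines the compact singular sets of one-bubble solutions completely.

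\begin{Corollary}\label{cor}
Let $d\in\{3,4\}$.
\begin{itemize}
\item[(a)] A nonempty compact set $K\subset\R^d$ is the singular set of a one-bubble solution if and only if $K$ is connected.
\item[(b)] Every closed connected subset of a cylinder $\{|\ul x|\le L\}$ is the singular set of a one-bubble solution.
\item[(c)] There are one-bubble solutions with $|x(t)|\to\infty$ as $t\to T^-$. They blow up in finite time, although $u(t)\to u^*$ in $H^1_{\rm loc}(\R^d)$ and $\Sigma(u)=\emptyset$.
\end{itemize}
In all three cases the solution can be chosen with the properties in Theorem \ref{main}.
\end{Corollary}

\begin{Rem}
(i) The singular set may be a closed ball, or a continuum of any Hausdorff dimension in $[1,d]$.

(ii) Continue a solution from (c) past $T$ by the small solution with data $u^*$. The result is a weak solution in $L^\infty_tH^1\cap C_tH^1_{\rm loc}$ whose energy drops by $E(W)$ at time $T$.

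(iii) The corollary does not contradict the conjectured decomposition of type II solutions into bubbles and radiation, see \cite[Section 1.1]{S}. It shows that a nonradial version of the conjecture cannot assert that the centers converge, or even that they stay bounded.

(iv) The radiation $u^*$ is smooth, but we prove no regularity of $u(t)$ beyond $H^1$. We do not classify the unbounded singular sets, and we do not treat $d\ge5$, where the nonlinearity is not a polynomial.
\end{Rem}

\subsection{Brief overview of earlier work}
\emph{Scattering and the threshold}. Scattering below the ground state is due to Kenig--Merle \cite{KM} for radial data. For general data see Killip--Visan \cite{KV} ($d\ge5$), Dodson \cite{Do} ($d=4$), and the preprints of Su--Zhao \cite{SZ} and Chung--Han \cite{CH} ($d=3$). Radial solutions of energy $E(W)$ were classified by Duyckaerts--Merle \cite{DM}. Nakanishi--Roy \cite{NR} studied slightly larger energies.

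\emph{On blow up sets}. For the mass-critical equation, Merle \cite{Me} obtained blow up on any finite set. Merle--Rapha\"el \cite{MR} conjectured that in this case mass always concentrates at finitely many points; see the recent preprint \cite{Mass}. For \eqref{NLS} in $d=3$, blow up on a sphere was found by Rapha\"el--Szeftel \cite{RS1} and Holmer--Roudenko \cite{HR}. These solutions are unbounded in $\dot H^1$. Cazenave--Han--Martel \cite{CHM} obtained arbitrary compact blow up sets for a nonconservative Schr\"odinger equation, where the mechanism is ODE blow up.

\emph{Type II solutions}. In $d=3$, Ortoleva--Perelman \cite{OP} constructed solutions concentrating in infinite time. Schmid \cite{S} obtained finite time blow up with $\lambda(t)=(T-t)^{-\frac12-\nu}$, $\nu>1$. T.~Kim \cite{K1} constructed smooth solutions with $\lambda(t)\sim(T-t)^{-2k}$ for all integers $k\ge1$. Both \cite{S} and \cite{K1} use the absence of embedded eigenvalues for the linearized operator, which is proved in \cite{K2}. Global two-bubble solutions exist for $d\ge6$, see \cite{J2,JLX}. All of these solutions are radial. Krieger--Schmid \cite{KS} constructed finite time blow up for the related Zakharov system in $d=4$.

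\emph{The method in this article}. We first construct the radiation and then attach the bubble to it, as in Jendrej \cite{J1} and Jendrej--Lawrie--Rodriguez \cite{JLR} for wave equations. The compactness and shooting scheme goes back to \cite{Me,CMM}. The combination of energy and virial estimates goes back to Rapha\"el--Szeftel \cite{RS2}, see also \cite{J2}. There are two new ingredients. The first is a radiation field that carries the bubble along a curve; it is built from accelerating packets of Berry--Balazs type \cite{BB}. The second is a nonlinear virial identity that involves the phase of the solution and has a sign near the ground states. Modulus and phase variables were used for the linearized equation in \cite{K2}. We need no dispersive estimate for the linearized flow and no information on embedded eigenvalues.

\subsection{Notation and Outline}
From now on time is reversed by $u(t)\mapsto\bar u(T-t)$, so that the singularity is at $t=0^+$.

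\textbf{The trap.} At distances much larger than $\lambda^{-1}$, a bubble looks like a point source $a|y-z|^{2-d}$. In $d=3$ this is the point interaction associated with a zero energy resonance, cf.\ \cite{AGHH}. The local mass of the bubble vanishes with $a$, so a very weak wave can move it. Put $\mu=e^{-i\pi/4}$ and let $\Phi$ be the smooth radial solution of
\begin{equation}\label{Phi}
\Delta\Phi=-i\Phi,\qquad \Phi(0)=\mu\quad(d=3),\qquad \Phi(0)=-\tfrac i2\quad (d=4).
\end{equation}
If the radiation near the bubble is close to $e^t\Phi(y)$ in suitable units, then the state $a=e^t$, $z=0$ is attracting. This is Proposition \ref{trap}, which is proved in Sections \ref{sec:cons} and \ref{sec:stab}.

\textbf{The guiding radiation.} The wave $e^t\Phi$ grows exponentially in $y$. In an accelerated frame, however, it can be imitated locally by a superposition of packets, each of which accompanies the bubble for about one unit of time. We therefore let the bubble spin on a shrinking circle around the prescribed curve. At time $t$ the units of length and amplitude are $\ell(t)$ and $e^{-\Lambda(t)}$, where
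\[
\ell(t)=t^{\frac56},\qquad \Lambda(t)=\tfrac32t^{-\frac23},\qquad \dot\Lambda=-\ell^{-2}.
\]
The packets needed at later times are much larger. They wait outside a cylinder, and the largest wait furthest out. This is carried out in Section \ref{sec:rad}. In Section \ref{sec:exact} we deduce Theorem \ref{main}.

\textbf{Notation.} We write $\ip{\phi}{\psi}=\re\int\phi\bar\psi$, $r=|y|$, $B_R=\{r<R\}$ and $j(u)=\im(\bar u\nabla u)$. Real and imaginary parts are denoted by $u^{(1)},u^{(2)}$. We identify $\R^2$ with $\C$. For a curve $X(t)$ in $\R^d$ put
\[
\xi=\tfrac12\dot X,\qquad \Theta(t,x)=\xi(t)\cdot(x-X(t))+\int_1^t|\xi(s)|^2ds .
\]
If $u$ solves \eqref{NLS}, then $\tilde u(t,y)=(e^{-i\Theta}u)(t,X(t)+y)$ solves
\begin{equation}\label{frame}
i\partial_t\tilde u+\Delta\tilde u+|\tilde u|^{p-1}\tilde u=(\dot\xi\cdot y)\tilde u .
\end{equation}

\section{Construction of the guiding radiation}\label{sec:rad}

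In this section we prove the following.

\begin{Prop}[Radiation]\label{rad}
Let $\gamma$ be as in Theorem \ref{main} and let $\epsilon>0$. There exist $t_0>0$, a smooth curve $X:(0,1]\to\R^d$ and a solution $v\in C^\infty([0,1],\cS(\R^d))$ of \eqref{NLS} with $\|v(0)\|_{H^1}\le\epsilon$ such that:
\begin{itemize}
\item[(a)] $X(t)=\gamma(\log\frac1t)+o(1)$ as $t\to0$, and $|\dot X|\lesssim t^{-1}$, $\ell^3|\ddot X|\le\epsilon$ on $(0,t_0]$;
\item[(b)] $\displaystyle\limsup_{t\to0}\big\|e^{\Lambda(t)}(e^{-i\Theta}v)(t,X(t)+\ell(t)\,\cdot)-\Phi\big\|_{C^2(B_1)}\le\epsilon$.
\end{itemize}
\end{Prop}

Constants in this section may depend on $\gamma$ and $\epsilon$. The time $t_0$ is chosen last.

\subsection{The trajectory}
Fix $L_0\ge10^3$ with $|\ul\gamma|+|\dot\gamma|\le10^{-4}L_0$. For a small number $\omega_0>0$, fixed below, set
\[
L(t)=L_0+t^{\frac1{30}},\qquad \omega(t)=\omega_0t^{-\frac12},\qquad c(t)=L_0^{-1}(\ul\gamma+\ul{\dot\gamma})(\log\tfrac1t)\in\C,
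\]
\[
\ul Y(t)=L(t)\,\frac{e^{i\omega(t)}+c(t)}{1+\overline{c(t)}e^{i\omega(t)}},\qquad \ul X(t)=t\int_t^1\ul Y(s)\frac{ds}{s^2},
\]
and $X_k(t)=\gamma_k(\log\frac1t)$ for $k\ge3$. Then $\ul Y$ is the planar part of $Y:=X-t\dot X$, and $|\ul Y(t)|=L(t)$. The tangent line at time $\sigma$ is
\begin{equation}\label{tangent}
X_\sigma(t):=X(\sigma)+(t-\sigma)\dot X(\sigma)=\Big(1-\frac t\sigma\Big)Y(\sigma)+\frac t\sigma X(\sigma).
\end{equation}
Let $g(t)=\frac12\ell(t)^3(\ul{\ddot X}(t),0)\in\R^2\times\{0\}$.

\begin{Lemma}\label{curve}
We have $X(t)=\gamma(\log\frac1t)+o(1)$. For small $t$,
\begin{gather}
|\ul X|\le10^{-3}L_0,\qquad t|\dot X|\le1.003\,L_0,\label{speed}\\
\tfrac15L_0\omega_0\le|g|\le\tfrac13L_0\omega_0,\qquad|\dot g|\lesssim t^{-\frac32},\qquad \ell^3\dot\xi=g+O(t^{\frac12}).\label{acc}
\end{gather}
If moreover $\sigma=t+n\ell(t)^2\in[\frac23t,2t]$ and $|n|\ge1$, then
\begin{equation}\label{chord}
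|n|^{\frac54}\lesssim\ell(t)^{-1}|X(t)-X_\sigma(t)|\lesssim n^2 .
\end{equation}
\end{Lemma}

\begin{proof}
Expand $\ul Y/L=c+(1-|c|^2)\sum_{k\ge1}(-\bar c)^{k-1}e^{ik\omega}$. After an integration by parts, the sum contributes $O(t^{1/2})$ to $\ul X$. The first term contributes $\ul\gamma(\log\frac1t)+O(t^{1/30})$. This gives the asymptotics of $X$, and then \eqref{speed}. The bounds \eqref{acc} follow from $t\ul{\ddot X}=-\ul{\dot Y}$ and $|c|\le10^{-4}$.

The upper bound in \eqref{chord} follows from \eqref{acc} and Taylor's formula. If $|\sigma-t|\le c_1t^{3/2}$ with $c_1$ small, the same argument gives a lower bound $\gtrsim n^2$. Otherwise we use
\[
\ul X(t)-\ul X_\sigma(t)=t\int_t^\sigma\big(\ul Y(s)-\ul Y(\sigma)\big)\frac{ds}{s^2}.
\]
On $[\frac23t,2t]$ we have $|\ul Y|=L_0+o(1)$, and $\arg\ul Y$ is monotone with derivative of size $t^{-3/2}$. Hence the mean of $1-\cos(\arg\ul Y(s)-\arg\ul Y(\sigma))$ between $t$ and $\sigma$ is bounded below. Taking the component along $\ul Y(\sigma)$ gives
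\[
|X(t)-X_\sigma(t)|\gtrsim|\sigma-t|/t=\ell(t)|n|t^{-\frac16}.
\]
Finally $t^{-1/6}\ge|n|^{1/4}$, because $|n|\le t^{-2/3}$.
\end{proof}

\subsection{Interior region $|x-X(t)|\lesssim t^{5/6}$}
Fix $\nu=\frac9{10}$. Let $\cG$ be the class of compactly supported functions with $|\partial^\alpha\phi|\le A^{|\alpha|+1}\alpha!^{1/\nu}$ for some $A$. A family is bounded in $\cG$ if $A$ and the supports are bounded. This Gevrey class contains cut-off functions and is stable under analytic multipliers and analytic changes of variables. Fourier transforms of its elements are $O(e^{-c|y|^\nu})$, see \cite[Chapter 1]{Ro}.

If $\hat\phi\in\cG$, then all derivatives of $e^{i\tau\Delta}\phi$ are bounded and
\begin{equation}\label{gev}
|\partial_y^\alpha e^{i\tau\Delta}\phi(y)|\lesssim_\alpha e^{-c|y|^\nu}\qquad\text{for }|y|\ge C|\tau|,
\end{equation}
uniformly for bounded families. Indeed, take $y=|y|e_1$ and use $\zeta_1-\tau|\zeta|^2/|y|$ as a new variable in the Fourier integral.

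For constant $g$, the propagator of $i\partial_\tau+\Delta-g\cdot y$ is given by the Avron--Herbst formula \cite{AH}, a special case of \eqref{frame}:
\begin{equation}\label{AHf}
S_g(\tau)\phi(y)=e^{-i(\tau g\cdot y+|g|^2\tau^3/3)}(e^{i\tau\Delta}\phi)(y+\tau^2g).
\end{equation}
If $g\ne0$ and $\hat\phi\in\cG$, this is $O(e^{-c|\tau|^{2\nu}})$ in $C^2(B_1)$.

\begin{Lemma}\label{airy}
There exist $g_0>0$ and functions $\phi_g\in\cS$, defined for $g\in\R^2\times\{0\}$ with $0<|g|\le g_0$, such that
\[
\Big\|\int_\R e^{-\tau}S_g(\tau)\phi_g\,d\tau-\Phi\Big\|_{C^2(B_1)}\le\epsilon .
\]
The map $g\mapsto\phi_g$ is continuous, and $\hat\phi_g$ is bounded in $\cG$ for $g$ in compact sets.
\end{Lemma}

\begin{proof}
By a rotation of the plane it suffices to treat the vector $ge_1$ with $g>0$. Write $\zeta=(\zeta_1,\zeta')$. Take $0\le\vartheta\in\cG(\R)$, $\vartheta\ne0$, and $A\in\cG(\R^{d-1})$, and put
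\[
\hat\phi(\zeta)=e^{i(\zeta_1^3/3+\zeta_1|\zeta'|^2)/g}\vartheta(\zeta_1)A(\zeta').
\]
The Fourier transform of $S_g(\tau)\phi$ is obtained by replacing $\vartheta(\zeta_1)$ with $\vartheta(\zeta_1+g\tau)$. Hence for $z\in i\R$ the convolution theorem and Airy's integral give
\[
\int e^{-z\tau}S_g(\tau)\phi(y)\,d\tau=c_g(z)\int A(\zeta')e^{i\zeta'\cdot y'}\Ai\big(g^{\frac13}y_1+g^{-\frac23}(|\zeta'|^2-iz)\big)d\zeta',
\]
where $c_g(z)=(2\pi)^{1-d}g^{1/3}\int e^{-z\tau}\vartheta(g\tau)d\tau$. Both sides are entire in $z$, so we may take $z=1$.

The zeros of $\Ai$ are real. For fixed $A_0\in\cG$ we can therefore choose
\[
A(\zeta')=\frac{A_0(\zeta')}{c_g(1)\Ai(g^{-2/3}(|\zeta'|^2-i))}.
\]
We have $\Ai'(w)/\Ai(w)\sim-\sqrt w$ as $w\to\infty$ in closed sectors avoiding the negative axis. Thus, as $g\to0$, the integral converges in $C^2(B_1)$ to
\begin{equation}\label{limitwave}
\int A_0(\zeta')\exp\big(i\zeta'\cdot y'-\sqrt{|\zeta'|^2-i}\;y_1\big)d\zeta' .
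\end{equation}

It remains to see that $\Phi$ lies in the closure of the linear space of functions \eqref{limitwave}. Suppose that a continuous functional $l$ on $C^2(\overline{B_1})$ annihilates this space. The entire function $k\mapsto l(e^{k\cdot y})$ then vanishes at $k=(-\sqrt{\zeta'\cdot\zeta'-i},i\zeta')$ for real $\zeta'$, hence for small complex $\zeta'$. These points form an open subset of the connected complex manifold $\{k\cdot k=-i\}$, so the function vanishes on all of it. Since $\Phi$ is a multiple of the mean of $e^{\mu\omega\cdot y}$ over $\omega\in S^{d-1}$, we get $l(\Phi)=0$. The Hahn--Banach theorem finishes the proof.
\end{proof}

Now fix $\omega_0$ so that $L_0\omega_0\le\min(\epsilon,g_0)$. For $0<\sigma\le t_0$ define the packet
\begin{equation}\label{packet}
\psi_\sigma(t,x)=\Big(\frac\sigma t\Big)^{\frac d2}e^{i\Theta_\sigma(t,x)+i\frac{|x-X_\sigma(t)|^2}{4t}}\,\big(e^{i\tau_\sigma\Delta}\phi_{g(\sigma)}\big)(y_\sigma),
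\end{equation}
where
\[
\tau_\sigma=\frac{\sigma(t-\sigma)}{t\,\ell(\sigma)^2},\quad y_\sigma=\frac{\sigma(x-X_\sigma(t))}{t\,\ell(\sigma)},\quad \Theta_\sigma(t,x)=\Theta(\sigma,x)-(t-\sigma)|\xi(\sigma)|^2 .
\]
By the pseudo-conformal and Galilean symmetries, $\psi_\sigma$ is a Schwartz solution of the free equation. Letting $t\to0$ and $t\to\infty$ in \eqref{packet}, and using the far field asymptotics of free waves, we find
\begin{align}
|\psi_\sigma(0,x)|&=C\sigma^{\frac d3}\big|\hat\phi_{g(\sigma)}\big(\tfrac12\sigma^{-\frac16}(Y(\sigma)-x)\big)\big|,\label{supp}\\
|\hat\psi_\sigma(t,\zeta)|&=C\sigma^{\frac d2}\big|\big(e^{i\sigma^{-2/3}\Delta}\phi_{g(\sigma)}\big)\big(2\sigma^{\frac16}(\zeta-\xi(\sigma))\big)\big|.\label{freq}
\end{align}
In particular $\psi_\sigma(0)$ is supported in $\{|x-Y(\sigma)|\le C\sigma^{1/6}\}$. For $0\le t\le1$, each Schwartz seminorm of $\psi_\sigma(t)$ is bounded by a power of $\sigma^{-1}$. For an interval $I\subset[0,t_0]$ set
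\[
\psi^I=\int_Ie^{-\Lambda(\sigma)}\psi_\sigma\frac{d\sigma}{\ell(\sigma)^2}.
\]

\begin{Lemma}\label{inner}
Part (b) of Proposition \ref{rad} holds with $\psi^{[2t/3,2t]}(t)$ in place of $v(t)$.
\end{Lemma}

\begin{proof}
Substitute $\sigma=t+n\ell(t)^2$ and $x=X(t)+\ell(t)y$ with $|y|\le1$. Differentiation in $\sigma$ shows
\[
\Theta_\sigma(t,x)-\Theta(t,x)=\int_t^\sigma\dot\xi(s)\cdot(x-X_s(t))\,ds .
\]
Let $n$ be bounded and $g=g(t)$. By \eqref{acc} and $\ell^2\ll t^{3/2}$, this difference is $n\,g\cdot y+|g|^2n^3/3+o(1)$ as $t\to0$. Likewise $y_\sigma=y+n^2g+o(1)$, $\tau_\sigma=-n+o(1)$ and $g(\sigma)=g+o(1)$. The quadratic phase in \eqref{packet} tends to zero. By \eqref{AHf},
\[
e^{\Lambda(t)-\Lambda(\sigma)}e^{-i\Theta}\psi_\sigma-e^nS_g(-n)\phi_g\to0\qquad\text{in }C^2(B_1).
\]
For large $|n|$ we have $|\tau_\sigma|\sim|n|$, and $|y_\sigma|\gtrsim|n|^{5/4}$ by \eqref{chord}. By \eqref{gev}, both terms are then $O(|n|^Ce^{|n|-c|n|^{9/8}})$ in $C^2(B_1)$. We conclude by dominated convergence and Lemma \ref{airy}.
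\end{proof}

\subsection{Remote region: the waiting packets}
For $0\le s<t_0$, let $v^s$ be the solution of \eqref{NLS} with $v^s(0)=\psi^{[s,t_0]}(0)$. We must show that nonlinear interactions do not send these large waves to the curve too early. We first control their frequencies. Put
\[
m_s(\zeta)=0.98\,\Lambda(s)\big(2s|\zeta|/L_0\big)^\nu\quad(s>0),\qquad m_0=0 .
\]

\begin{Lemma}\label{wiener}
If $t_0$ is small, then $v^s\in C^\infty([0,1],\cS)$ and $\|v^s(0)\|_{H^1}\le\epsilon$. Uniformly in $s$ and $t\in[0,1]$, the function $v^s(t)$ is bounded in every $H^k$, and $\|e^{m_s}\widehat{v^s}(t)\|_{L^1\cap L^2}\le1$.
\end{Lemma}

\begin{proof}
The weight $m_s$ is even and subadditive. It increases with $s$, because $\nu>\frac23$. For $\sigma\ge s$, \eqref{speed} gives
\[
m_s(\zeta)\le m_\sigma(\zeta)\le0.99\,\Lambda(\sigma)+C\sigma^{\frac7{30}}|\zeta-\xi(\sigma)|^\nu .
\]
Where $|\zeta-\xi(\sigma)|\le C\sigma^{-5/6}$, the last term is $O(\sigma^{-31/60})=o(\Lambda(\sigma))$. Elsewhere it is absorbed by the factor $\exp(-c\sigma^{3/20}|\zeta-\xi(\sigma)|^\nu)$ provided by \eqref{gev} and \eqref{freq}. Thus
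\[
\|e^{m_s}\widehat{v^s}(0)\|_{L^1\cap L^2}\lesssim\int_0^{t_0}e^{-\Lambda(\sigma)/200}d\sigma,
\]
which is small. This norm is an algebra norm, uniformly in $s$. It is invariant under conjugation and under the free flow. Since the nonlinearity is a polynomial, the contraction principle applies on $[0,1]$. The remaining claims follow from the bounds on the seminorms of $\psi_\sigma$ and persistence of regularity and decay.
\end{proof}

The frequency bound implies an approximately finite speed of propagation.

\begin{Lemma}\label{finite}
Let $1\le b\le2$ and let $s>0$ be small. For $0\le t\le s$,
\[
\|v^s(t)\|_{L^2(|\ul x|\le L(s)-s^{1/7}-bL_0t/s)}\le e^{-0.95\,b^\nu\Lambda(s)} .
\]
\end{Lemma}

\begin{proof}
Write $v=v^s$, $V=bL_0/s$ and $K=0.495\,V$. Take $\chi\in\cG$ with $0\le\chi\le1$, supported in $B_1$ and equal to $1$ on $B_{0.99}$. Let $P$ be the Fourier multiplier $i\zeta\chi(\zeta/K)$. By Lemma \ref{wiener},
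\[
\|\nabla v-Pv\|_{L^2}\le e^{-0.96\,b^\nu\Lambda(s)} .
\]
For a small constant $\beta>0$ define
\[
\varrho=L(s)-s^{\frac17}-Vt-|\ul x|,\quad q=e^{-|\beta K\varrho|^\nu},\quad \mathsf w=\int_{-\infty}^{\beta K\varrho}e^{-2|\tau|^\nu}d\tau .
\]
The kernel of $P$ is $O(K^{d+1}e^{-c|Kx|^\nu})$, and $|q(x)/q(x')-1|\le e^{|\beta K(x-x')|^\nu}-1$. By Schur's test, $\|qPq^{-1}-P\|_{L^2\to L^2}\le C\beta^\nu K$. Hence $\|qPv\|_{L^2}\le0.499\,V\|qv\|_{L^2}$ if $\beta$ is small. The local conservation of mass gives
\[
\frac d{dt}\int\mathsf w|v|^2\le\beta K\big(-V\|qv\|_{L^2}^2+2\|qv\|_{L^2}\|q\nabla v\|_{L^2}\big)\lesssim e^{-1.92\,b^\nu\Lambda(s)} .
\]
The function $L(\sigma)-C\sigma^{1/6}$ increases on $[0,t_0]$. So \eqref{supp} shows $\varrho\le-\frac12s^{1/7}$ on the support of $v(0)$. There $\mathsf w\lesssim\exp(-cs^{-6\nu/7})$, which is negligible because $\frac{6\nu}7>\frac23$. Finally $\mathsf w\gtrsim1$ where $\varrho\ge0$.
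\end{proof}

\subsection{The final radiation field}
\begin{proof}[Proof of Proposition \ref{rad}]
Let $v=v^0$. Part (a) is contained in Lemma \ref{curve}. Fix a small $t$ and write $\Lambda=\Lambda(t)$, $\psi=\psi^{[2t/3,2t]}$. We compare $v$ with $v^{2t}+\psi$ at times $0\le t'\le t$. Since $2^{-2/3}>0.62$, $3^{-2/3}>0.48$ and $(3/2)^{2/3}>1.3$, we have
\begin{gather*}
\|\psi(t')\|_{L^2\cap L^\infty}\le e^{-0.62\Lambda},\qquad\|(v^{2t}-v^{3t})(t')\|_{L^2}\le e^{-0.48\Lambda},\\
\|(v-v^{2t}-\psi)(0)\|_{L^2}\le e^{-1.3\Lambda}.
\end{gather*}
The second bound uses the $L^2$ estimate for the difference of two bounded solutions. Let
\[
\Omega(t')=\{|\ul x|\le L(3t)-(3t)^{\frac17}-0.47L_0t'/t\}.
\]
Lemma \ref{finite} with $s=3t$, $b=1.4$ gives $\|v^{3t}(t')\|_{L^2(\Omega(t'))}\le e^{-0.6\Lambda}$. Hence $\|v^{2t}(t')\|_{L^2(\Omega(t'))}\lesssim e^{-0.48\Lambda}$.

On the other hand, let $\sigma\in[\frac23t,2t]$, so that $\frac{t'}{2t}\le\frac{t'}\sigma\le\frac32$. By \eqref{tangent} and \eqref{speed},
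\[
|\ul X_\sigma(t')|\le\Big|1-\frac{t'}\sigma\Big|L(2t)+10^{-3}\frac{t'}\sigma L_0\le L(2t)-0.49L_0\frac{t'}t .
\]
So $X_\sigma(t')$ has distance $\gtrsim t^{1/30}$ from the complement of $\Omega(t')$. On this complement, the variables in \eqref{packet} satisfy $|y_\sigma|\gtrsim t^{1/5}/t'$ and $|\tau_\sigma|\lesssim t^{1/3}/t'$. By \eqref{gev}, the $L^2$ norm of $\psi(t')$ there is $O(\exp(-ct^{-0.72}))$.

Thus $v^{2t}+\psi$ solves \eqref{NLS} on $[0,t]$ up to an error whose $L^2$ norm is
\[
\lesssim\big\|(|v^{2t}|+|\psi|)\psi\big\|_{L^2}\lesssim e^{-1.1\Lambda}.
\]
Gronwall's inequality yields $\|(v-v^{2t}-\psi)(t)\|_{L^2}\lesssim e^{-1.1\Lambda}$.

Now apply Lemma \ref{finite} with $s=2t$ and $b=1.98$. At time $t$ its region contains $\{|\ul x|\le0.01L_0\}$, hence the unit ball around $X(t)$. Also $0.95\cdot1.98^{0.9}\cdot2^{-2/3}>1.1$. Therefore $v(t)-\psi(t)=O(e^{-1.1\Lambda})$ in $L^2$ of this ball. By interpolation with the $H^k$ bounds it is $O(e^{-1.05\Lambda})$ in $C^2$. The factor $e^{-i\Theta}$ costs only a power of $t$, so (b) follows from Lemma \ref{inner}.
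\end{proof}

\section{Completion to exact solutions: Final iteration}\label{sec:exact}

\subsection{The rescaled system}
On time intervals of length comparable to $\ell^2$ we work in the frame \eqref{frame}, with unit length $\ell$ and unit amplitude $\delta\ll1$. This leads to
\begin{equation}\label{sys}
i\partial_tu+\Delta u+F(u)=(g(t)\cdot y)u,\qquad F(u)=\delta^{p-1}|u|^{p-1}u .
\end{equation}
We parametrize the ground states of $\Delta u+F(u)=0$ by their tails:
\[
W_{a,z}(y)=a\,(\rho^2+|y-z|^2)^{-\frac{d-2}2},\qquad d(d-2)\rho^2=(\delta|a|)^{p-1}.
\]
Here $a=|a|e^{i\theta}\in\C\setminus\{0\}$ and $z\in\R^d$. Then $\delta W_{a,z}=e^{i\theta}W_\lambda(\cdot-z)$ with $\lambda=\sqrt{d(d-2)}/\rho$. Moreover $\int F(W_{a,z})=c_da$, with $c_3=4\pi$ and $c_4=4\pi^2$.

Let $\cL\phi=-\Delta\phi-W^{p-1}(p\,\phi^{(1)}+i\phi^{(2)})$. The generators of the symmetries are $D_0=i$, $D_k=\partial_k$ for $1\le k\le d$, and $D_{d+1}=\frac{d-2}2+x\cdot\nabla$. They satisfy $\cL D_kW=0$. We use the following known facts.

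\begin{Lemma}\label{spec}
There exist $\kappa>0$ and nonzero radial $\mathcal Y_\pm\in\cS$ with $-i\cL\mathcal Y_\pm=\pm\kappa\mathcal Y_\pm$. With $\mathcal Z_\pm=\cL\mathcal Y_\mp$, all $\phi\in\dot H^1$ satisfy
\[
\ip{\cL\phi}\phi\ge c\|\nabla\phi\|_{L^2}^2-C\sum_\pm\ip{\mathcal Z_\pm}\phi^2-C\sum_k\ip{\Delta D_kW}\phi^2 .
\]
\end{Lemma}

For radial functions this is \cite[Lemmas 5.1 and 5.2]{DM}. For functions with vanishing spherical means it follows from \cite{BE}: the spectrum of $-W^{1-p}\Delta$ is discrete, and its two lowest eigenvalues are $1$ and $p$, with eigenfunctions $W$ and $D_1W,\dots,D_{d+1}W$ respectively.

Let $u,v$ solve \eqref{sys} and put $w=u-v$. Suppose $\delta w$ is close in $\dot H^1$ to a ground state. The implicit function theorem gives a unique decomposition
\begin{equation}\label{decomp}
w=W_{a,z}+f,\qquad\ip{\Delta D_kW}{\tilde f}=0\quad(0\le k\le d+1),
\end{equation}
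in which $\tilde f(x)=\delta e^{-i\theta}\lambda^{-\frac{d-2}2}f(z+x/\lambda)$ is small. We put $b_\pm=\ip{\mathcal Z_\pm}{\tilde f}$.

The reference state is $a=e^t$, $z=0$, $v=Mv_0$ and $f=f_0$, where $v_0=e^t\Phi$ and
\[
M=1,\quad f_0=e^t\,\frac{e^{-\mu r}-1}r\quad(d=3);\qquad M=|\log\delta|,\quad f_0=0\quad(d=4).
\]
With $h=f-f_0$ we set
\[
\mathbf d(t)=e^{-t}\big(|a-e^t|+|az|+M^{-\frac12}\|\nabla h\|_{L^2}\big),\qquad\mathbf m(t)=e^{-2t}M^{-1}\|w\|_{L^2}^2 .
\]

\begin{Prop}[Stability of the trap]\label{trap}
There is $C_1\ge1$, depending only on $d$, with the following property. For every $S\ge1$ there exist $\eta\in(0,e^{-3S})$ and $\epsilon>0$ such that the following holds. Let $S'\le S$ and let $u,v\in C^\infty([0,S'],\cS)$ solve \eqref{sys}. Assume that on $[0,S']$ we have \eqref{decomp} and
\begin{gather}
\delta+|g|+\delta\|v\|_{W^{2,\infty}(\R^d)}+\|M^{-1}v-v_0\|_{C^2(B_1)}\le\epsilon,\label{H1}\\
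\mathbf d\le e^S\eta,\qquad\mathbf m\le200,\qquad|b_\pm|\le\delta^{\frac54}.\label{H2}
\end{gather}
If $\mathbf d(0)\le\eta$ and $\mathbf m(0)\le100$, then on $[0,S']$
\begin{gather}
\mathbf d(t)\le C_1(1+t)^2e^{-t}\eta,\label{C1}\\
\mathbf m(t)\le50(1+e^{-2t}),\qquad|\lambda^{-2}\dot b_\pm\mp\kappa b_\pm|\le\delta^{\frac74}.\label{C2}
\end{gather}
\end{Prop}

The proof is given in Sections \ref{sec:cons} and \ref{sec:stab}. Since $C_1$ does not depend on $S$, we can fix $S$ with $C_1(1+S)^2e^{-S}\le\frac14$. Let $\eta,\epsilon$ be the corresponding constants.

\subsection{The final iteration}
\begin{proof}[Proof of Theorem \ref{main}]
\underline{Step 1}. \emph{Time windows.} Take $X$ and $v$ from Proposition \ref{rad}, with $\min(\epsilon_0,e^{-S}\epsilon/10)$ in place of $\epsilon$. For small $\sigma$ define the small number $\delta(\sigma)$ by
\[
\delta M=\ell(\sigma)^{\frac{d-2}2}e^{-\Lambda(\sigma)} .
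\]
For a solution $u$ of \eqref{NLS}, $0\le t\le S$ and $\sigma'=\sigma+\ell(\sigma)^2t$, put
\[
u_{[\sigma]}(t,y)=\delta(\sigma)^{-1}\ell(\sigma)^{\frac{d-2}2}(e^{-i\Theta}u)\big(\sigma',X(\sigma')+\ell(\sigma)y\big).
\]
This function solves \eqref{sys} with $\delta=\delta(\sigma)$ and $g=\ell(\sigma)^3\dot\xi(\sigma')$. As $\sigma\to0$,
\begin{equation}\label{ratios}
\ell(\sigma')/\ell(\sigma)\to1,\qquad\delta(\sigma')/\delta(\sigma)\to e^t,\qquad\partial_t\log\delta(\sigma')\to1 .
\end{equation}
Further $\delta\|v_{[\sigma]}\|_{W^{2,\infty}}\lesssim\ell^{1/2}(\ell/\sigma)^2=\sigma^{1/12}$. Thus $v_{[\sigma]}$ satisfies \eqref{H1} on $[0,S]$ for all $\sigma\le T$, provided $T$ is small.

Let $\mathbf d_*(\sigma)$, $\mathbf m_*(\sigma)$ and $b^*_\pm(\sigma)$ be the values of $\mathbf d,\mathbf m,b_\pm$ at $t=0$ for the pair $u_{[\sigma]},v_{[\sigma]}$. The decomposition \eqref{decomp} commutes with scaling. By \eqref{ratios}, as long as these quantities are bounded,
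\begin{equation}\label{compat}
\mathbf d_*(\sigma')=\mathbf d(t)+o(1),\qquad\mathbf m_*(\sigma')=\mathbf m(t)+o(1),\qquad b^*_\pm(\sigma')=b_\pm(t)
\end{equation}
as $\sigma\to0$. We shall propagate the bounds
\begin{equation}\label{boot}
\mathbf d_*\le3C_1\eta,\qquad\mathbf m_*\le150,\qquad|b^*_\pm(\sigma)|\le\delta(\sigma)^{\frac32}.
\end{equation}

We have $|\xi|\lesssim\sigma^{-1}$, while $\delta(\sigma)$ is exponentially small. So \eqref{boot} implies, in the original variables,
\begin{equation}\label{close}
\|(u-v)(\sigma)\|_{L^2}+\|(u-v)(\sigma)-e^{i\alpha}W_\lambda(\cdot-x)\|_{\dot H^1}\le\delta(\sigma)^{\frac12}
\end{equation}
for some $\alpha$, some $\lambda\sim\ell^{-1}\delta^{-2/(d-2)}$ and some $x$ with $|x-X(\sigma)|\le\ell(\sigma)$. Here the factor $e^{i\Theta}$ is handled by the $L^2$ bound and by
\[
\|(e^{i\xi\cdot x}-1)\nabla W_\lambda\|_{L^2}\lesssim(|\xi|/\lambda)^{\frac{d-2}3}.
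\]
On a compact subinterval of $(0,T]$, \eqref{close} confines $u$ to a small neighborhood of a compact subset of $\dot H^1$. By the local theory \cite{CW,KM}, the solution therefore exists as long as \eqref{boot} holds, with Strichartz bounds depending only on the subinterval.

\underline{Step 2}. \emph{Data.} Let $T_n\to0$. We prescribe $u(T_n)$ through $w=(u-v)_{[T_n]}(0)$. Start from the Schwartz function
\[
W_{1,0}\,e^{-\mu\sqrt{\rho^2+r^2}}\quad(d=3),\qquad W_{1,0}\,e^{-r^2}\quad(d=4).
\]
It has the form $W_{1,0}+f$ with $\|\nabla(f-f_0)\|_{L^2}=o(M^{1/2})$ as $n\to\infty$, and its mass is at most $20M$. Also $\delta^{-1}M^{-1/2}\tilde f\rightharpoonup0$ in $\dot H^1$.

The functions $\Delta D_kW$ and $\mathcal Z_\pm$ are linearly independent. Given $\beta\in[-1,1]$, we add to $\tilde f$ a combination of fixed Schwartz functions, with coefficients $o(\delta M^{1/2})$, so that the orthogonality conditions hold and
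\[
b^*_-(T_n)=0,\qquad b^*_+(T_n)=\beta\,\delta(T_n)^{\frac32}.
\]
The data depend continuously on $\beta$. For large $n$ they satisfy $\mathbf d_*(T_n)\le\eta$ and $\mathbf m_*(T_n)\le100$. The solution remains a Schwartz function as long as it exists.

\underline{Step 3}. \emph{Iteration and shooting.} Let $[T_n,T^*]$ be the maximal subinterval of $[T_n,T]$ on which \eqref{boot} holds. Put $\sigma_0=T_n$ and $\sigma_{k+1}=\sigma_k+S\ell(\sigma_k)^2$. By \eqref{compat}, the bounds \eqref{boot} imply \eqref{H2} in each window, if $T$ is small. Proposition \ref{trap} and the choice of $S$ give inductively
\[
\mathbf d_*(\sigma_k)\le\eta,\qquad\mathbf m_*(\sigma_k)\le100 .
\]
They also give $\mathbf d_*\le2C_1\eta$ and $\mathbf m_*\le101$ on all of $[T_n,T^*]$.

By \eqref{C2} and \eqref{ratios}, the derivative of $|b^*_-|\delta^{-3/2}$ is negative whenever this quantity equals $1$. The derivative of $|b^*_+|\delta^{-3/2}$ is positive whenever it equals $1$. So $T^*<T$ can only result from a transversal exit with $b^*_+=\pm\delta^{3/2}$. The two corresponding sets of parameters $\beta$ are disjoint and relatively open, and they contain $\pm1$ respectively. By connectedness some $\beta$ belongs to neither. This yields a solution $u_n$ satisfying \eqref{close} on $[T_n,T]$.

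\underline{Step 4}. \emph{The limit.} The $u_n$ are bounded in $L^\infty_tH^1$ and $\partial_tu_n$ is bounded in $L^\infty_tH^{-1}$. Their variance is bounded at $T_n$, hence on $[T_n,T]$, because $\frac d{dt}\|xu_n\|_{L^2}\le2\|\nabla u_n\|_{L^2}$. A subsequence converges weakly in $H^1$ at each time in $(0,T]$, and locally uniformly in time in $L^2$.

The limit $u$ solves \eqref{NLS} with locally finite Strichartz norms, so $u\in C((0,T],H^1)$. At each time the parameters in \eqref{close} lie in a compact set, so $u$ satisfies \eqref{close} as well. By the implicit function theorem the parameters can be chosen continuous, with the same asymptotics. We have $\log\lambda=\frac2{d-2}\Lambda(t)+O(|\log t|)$. Letting $t\to0$ gives $E(u)=E(W)+E(v(0))$. Reversing time proves the theorem with $u^*=\overline{v(0)}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The bubble in \eqref{form} tends to zero in $L^2_{\rm loc}$, and its gradient concentrates at $x(t)$. Hence $\Sigma(u)$ is the set of accumulation points of $x(t)$ in $\R^d$. The set of accumulation points in $\R^d\cup\{\infty\}$ is connected. If $\Sigma(u)$ is compact and nonempty, this set cannot contain $\infty$, and so $\Sigma(u)$ is connected.

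Conversely, let $K\ne\emptyset$ be a closed connected subset of a cylinder. Its $\frac1n$-neighborhood is open and connected. It therefore contains a smooth loop, based at a fixed point of $K$, which passes within $\frac1n$ of each point of $K\cap B_n$. Run through these loops in succession, coming to rest between them, and so slowly that three derivatives stay bounded. The resulting curve $\gamma$ accumulates exactly on $K$. This proves (a) and (b). For (c) take $\gamma(s)=se_d$.
\end{proof}

\section{Conservation laws near a concentrated ground state}\label{sec:cons}

In this section and the next we assume the hypotheses of Proposition \ref{trap} and write $\cW=W_{a,z}$. Let $\chi=\chi_R$ be a standard radial cut-off, equal to $1$ on $B_R$ and supported in $B_{2R}$, with $R\le\frac14$. The parameters are chosen in the order $S$, $R$, $\eta$, $\epsilon$. We use the following conventions, all of them uniform in time and in the solutions.
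\begin{itemize}
\item[$\circ$] The letter $C$ denotes constants depending only on $d$. Constants in $\lesssim$ and $O(\cdot)$ may depend on $S$, and those in $O_R(\cdot)$ also on $R$.
\item[$\circ$] $o_\epsilon$ denotes a quantity tending to zero as $\epsilon\to0$, the other parameters and all test functions being fixed. We may assume it is at most $\eta^3$, and we do not always display it.
\item[$\circ$] $A=o(\eta^k)$ means $\lim_{\eta\to0}\limsup_{\epsilon\to0}\eta^{-k}\sup|A|=0$.
\item[$\circ$] For arbitrary $0\le t_1\le t_2\le S'$ we write $[A]=A(t_2)-A(t_1)$, and $\int A\,dt$ is taken over $[t_1,t_2]$.
\end{itemize}
By \eqref{H2}, the quantities $a-e^t$, $\theta$, $z$ and $M^{-1/2}\|\nabla h\|_{L^2}$ are $O(\eta)$. Define the local energy by
\[
\eR^2=M^{-1}\int_{B_{2R}}\Big(\frac rR\Big)^{\frac12}\Big(|\nabla h|^2+\frac{|h|^2}{r^2}\Big)dy .
\]
By Hardy's inequality, the sum of $\eR^2$ over dyadic $R$ is $O(\eta^2)$. So for each $n\ge2$ there is $R\in\{2^{-n},\dots,2^{-2n}\}$ with
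\begin{equation}\label{pigeon}
\int_0^{S'}\eR^2\,dt\lesssim\frac{\eta^2}n .
\end{equation}

\subsection{Mass, energy and the hyperbolic modes}
Let $\mathcal F(u)=\frac{\delta^{p-1}}{p+1}|u|^{p+1}$ and define
\begin{gather*}
Q(\phi)=\|\nabla\phi\|_{L^2}^2-\ip{F'(\cW)\phi}\phi,\\
\cE=\|\nabla w\|_{L^2}^2-2\int\big(\mathcal F(v+w)-\mathcal F(v)-\re(\overline{F(v)}w)\big)-2\delta^{-2}E(W).
\end{gather*}

\begin{Lemma}\label{global}
We have
\begin{align}
\tfrac d{dt}\|w\|_{L^2}^2&=2c_dM\im(a\overline{v_0(z)})+o_\epsilon M,\label{mass}\\
\cE&=Q(f)-2c_dM\re(a\overline{v_0(z)})+o_\epsilon M,\label{E1}\\
\dot\cE&=-2c_dM\re(a\overline{v_0(z)})+o_\epsilon M,\label{E2}\\
\|\nabla h\|_{L^2}^2&\le CQ(h)+o_\epsilon .\label{coer}
\end{align}
If $d=3$ and $\Psi(y)$ is a Lipschitz function such that $\Psi$ and $\nabla\Psi$ decay exponentially, then
\begin{equation}\label{weak}
\tfrac d{dt}\ip{i\Psi}w=-\ip{\nabla\Psi}{\nabla f}+o_\epsilon .
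\end{equation}
\end{Lemma}

\begin{proof}
The equation for $w$ is
\begin{equation}\label{weq}
\begin{gathered}
\partial_tw=i\big(\Delta w+F(w)-(g\cdot y)w\big)+iN,\\
N=F(v+w)-F(v)-F(w).
\end{gathered}
\end{equation}
Since $\rho\sim\delta^{2/(d-2)}$ and $\|\nabla f\|_{L^2}\lesssim M^{1/2}$, the inequalities of H\"older and Sobolev give
\[
\delta^{p-1}\int_{B_1}\big(1+|w|^{p-1}+|\cW|^{p-1}|f|+|f|^p\big)\lesssim\delta^{\frac12}.
\]
On $B_1$ we have $|v|\lesssim M$. Outside $B_1$ we have $|v|\le\epsilon/\delta$ and $\|w\|_{H^1(B_1^c)}\lesssim M^{1/2}$, so
\[
\delta^{p-1}\int_{B_1^c}(\epsilon/\delta)^k|w|^{p+1-k}=o_\epsilon M,\qquad1\le k\le p-1 .
\]
Consider $\delta^{p-1}$ times the integral of a monomial of degree $p+1$ in $v,w$ and their conjugates, with $1\le k\le p-1$ factors $v$. These bounds show that it is $o_\epsilon M$ unless $k=1$. If $k=1$, we may restrict to $B_1$ and replace $w$ by $\cW$. Note also that $F(\cW)/(c_da)$ is an approximate identity centered at $z$.

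Now $\frac d{dt}\|w\|_{L^2}^2=-2\ip{iw}N$. Its part linear in $v$ is $-2\ip{iF(w)}v$, which gives \eqref{mass}. In the same way, Taylor's formula for $E$ at the ground state gives \eqref{E1}. Next,
\[
\dot\cE=-2g\cdot\int j(w)-2\big\langle F(v+w)-F(v)-F'(v)w,\;i(\Delta v+F(v))\big\rangle .
\]
The function $i(\Delta v+F(v))$ is $M(v_0+o_\epsilon)$ on $B_1$ and $O(\epsilon/\delta)$ everywhere. Since $j(\cW)=0$ and $|\nabla\cW|\le C|\cW|/|y-z|$, we have
\begin{equation}\label{jbound}
|j(\cW+\phi)|\le C|\cW|\Big(|\nabla\phi|+\frac{|\phi|}{|y-z|}\Big)+|\phi||\nabla\phi| .
\end{equation}
Using this on $B_1$, with Hardy's inequality, gives $\int|j(w)|\lesssim M$. This proves \eqref{E2}. The identity \eqref{weak} follows from \eqref{weq}, the equation $\Delta\cW+F(\cW)=0$ and the same estimates.

Finally, $\delta^{-1}\tilde f_0$ is bounded in $\dot H^1$ and tends to zero uniformly. So Lemma \ref{spec}, applied to $\delta^{-1}(\tilde f-\tilde f_0)$, and the bound $|b_\pm|\le\delta^{5/4}$ give \eqref{coer}.
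\end{proof}

\begin{proof}[Proof of \eqref{C2}]
By \eqref{mass}, $\frac d{dt}\|w\|_{L^2}^2\le100Me^{2t}$. This gives the bound for $\mathbf m$. Rescaling \eqref{weq} yields
\[
\lambda^{-2}\partial_t\tilde f=-i\cL\tilde f+\sum_km_kD_k(W+\tilde f)+\mathcal R,
\]
where the real numbers $m_k$ are the rescaled derivatives of the parameters. The remainder $\mathcal R$ consists of terms at least quadratic in $\tilde f$, terms containing the rescaled radiation $\tilde v$, and the potential term, which carries a factor $\lambda^{-2}\lesssim\delta^2$.

We have $\|\tilde f\|_{\dot H^1}\lesssim\delta M^{1/2}$. Also $|\tilde v|\lesssim\delta^2M$ for $|x|\le\lambda/2$, and $|\tilde v|\lesssim\delta$ everywhere. So the pairing of $\mathcal R$ with any function of size $O(\langle x\rangle^{-d-2})$ is $O(\delta^2M)$. Pairing the equation with $\Delta D_kW$ gives $|m_k|\lesssim\delta M^{1/2}$. Pairing it with $\mathcal Z_\pm$, which is orthogonal to all $D_kW$, gives $\lambda^{-2}\dot b_\pm=\pm\kappa b_\pm+O(\delta^2M)$.
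\end{proof}

\subsection{A virial identity with a sign}
The usual virial identity produces $\int|\nabla u|^2-\delta^{p-1}|u|^{p+1}$, which has no sign near the ground state. We cancel this term by adding a function of the phase. Let $\varphi$ be smooth, real and $2\pi$-periodic. For $u=\varrho e^{i\vartheta}$ with $\varrho=|u|$, put
\begin{gather*}
\Gamma(u)=\varrho^2\varphi(\vartheta),\qquad J(u)=\varphi'(\vartheta)\varrho\nabla\varrho-2\varphi(\vartheta)j(u),\\
B(u)=(1+\varphi'(\vartheta))\varrho^2|\nabla\vartheta|^2+(1-\varphi'(\vartheta))|\nabla\varrho|^2-\varphi''(\vartheta)\varrho\nabla\varrho\cdot\nabla\vartheta .
\end{gather*}
All three are set to zero where $u=0$.

\begin{Lemma}\label{virial}
Let $u$ be a smooth solution of \eqref{sys} and put $V=\delta^{p-1}|u|^{p-1}-g\cdot y$. Then
\begin{equation}\label{local}
\partial_t\Gamma(u)=\dv J(u)+B(u)-|\nabla u|^2+\varphi'(\vartheta)V|u|^2,
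\end{equation}
and
\begin{equation}\label{vir}
\begin{split}
\frac d{dt}\int\chi\big(\tfrac12y\cdot j(u)&+\Gamma(u)\big)=\int\chi B(u)+O\Big(|g|\int\chi|u|^2\Big)\\
&+\int\Big(r\chi'|\partial_ru|^2-\tfrac14\Delta(d\chi+r\chi')|u|^2-\nabla\chi\cdot J(u)\Big)\\
&-\delta^{p-1}\int\Big(\chi(1-\varphi'(\vartheta))+\frac{r\chi'}d\Big)|u|^{p+1}.
\end{split}
\end{equation}
\end{Lemma}

\begin{proof}
Where $u\ne0$, \eqref{local} follows from the equations
\[
\partial_t\varrho^2=-2\dv(\varrho^2\nabla\vartheta),\qquad\varrho\,\partial_t\vartheta=\Delta\varrho-\varrho|\nabla\vartheta|^2+V\varrho .
\]
The differential $\Gamma'$ is Lipschitz on $\C$, so $J=\Gamma'(u)[i\nabla u]$ is locally Lipschitz. Its divergence and $\nabla u$ vanish almost everywhere on $\{u=0\}$. Hence \eqref{local} holds in distributions. Now add one half of the momentum identity
\[
\frac d{dt}\int Z\cdot j(u)=\int2\re(\partial_kZ_l\,\partial_k\bar u\,\partial_lu)-\tfrac12(\Delta\dv Z)|u|^2+(Z\cdot\nabla V)|u|^2
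\]
for the vector field $Z=\chi y$. This gives \eqref{vir}.
\end{proof}

We use two choices of $\varphi$. The function $\varphi_0(s)=\frac12\sin2s$ gives the quadratic expressions
\[
\Gamma_0(u)=u^{(1)}u^{(2)},\qquad B_0(u)=2|\nabla u^{(2)}|^2,
\]
and a quadratic flux $J_0$.

For the second choice, take a smooth function $\omega:[0,\pi]\to[0,\pi]$ with $\omega=0$ near $0$, $\omega(\pi-s)=\pi-\omega(s)$ and $0\le\omega'\le2$. Let $\varphi$ be the odd periodic function with $\varphi'(s)=\cos\omega(|s|)$ on $[-\pi,\pi]$. Then $\varphi(s)=s$ near $0$, and $(\varphi'')^2\le4(1-(\varphi')^2)$. From now on $\Gamma,J,B$ refer to this choice. We claim
\begin{equation}\label{Bbound}
0\le B(\cW+\phi)\le C\Big(|\nabla\phi|^2+\frac{|\phi|^2}{|y-z|^2}\Big).
\end{equation}
The lower bound is the discriminant inequality just stated. Where $|\phi|\ll|\cW|$, we have $B(u)=2|j(u)|^2/|u|^2$ and use \eqref{jbound}. Elsewhere we use $B(u)\le C|\nabla u|^2$. Moreover, since $\arg\cW=\theta$ is small,
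\begin{equation}\label{bad}
|\cW+\phi|\le C|\phi|\qquad\text{wherever }\varphi'(\arg(\cW+\phi))\ne1 .
\end{equation}
Therefore the last line of \eqref{vir} is $o_\epsilon$ for $\cW+\phi$, whenever $\|\phi\|_{H^1(B_1)}\lesssim M^{1/2}$.

\section{Stability of the trapped bubble}\label{sec:stab}

It remains to prove \eqref{C1}. In both dimensions, the relative energy $Q(h)$ changes essentially through a drift of the phase of the bubble. Lemma \ref{virial} shows that this drift has the good sign when $|a|$ increases.

\subsection{Dimension $d=4$}
Here the local mass of the bubble is logarithmically large, and the parameters obey ordinary differential equations. Define
\[
(\mathsf m,\mathsf x,\mathsf p,\mathsf v)=\frac1{2\pi^2M}\int\chi\Big(|w|^2,\;y|w|^2,\;j(w),\;\tfrac12y\cdot j(w)+\Gamma(w)\Big).
\]
We have $\int\chi|\cW|^2=2\pi^2M|a|^2+O_R(1)$, while $|y-z|\cW$ is bounded in $L^2(B_1)$. By \eqref{jbound} and Hardy's inequality,
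\begin{equation}\label{stat4}
\begin{gathered}
\mathsf m=|a|^2+O(R^2\eta^2),\qquad\mathsf x=|a|^2z+O(\eta^2),\qquad\mathsf p=O(\eta),\\
\mathsf v=|a|^2\theta+\tfrac12z\cdot\mathsf p+O(R^2\eta^2),\qquad|\mathsf p(0)|\le C\eta .
\end{gathered}
\end{equation}

We differentiate these quantities using \eqref{weq}, where now $N=F'(w)v+F'(v)w$. The second term contributes $o_\epsilon$, since $\delta^2M^2\|w\|_{L^2}\|w\|_{H^1}\lesssim\delta M^{5/2}$. For the first term we use the symmetry of $F'(w)$ and
\[
F'(w)\nabla w=\nabla F(w),\qquad F'(w)w=3F(w),\qquad F'(w)(iw)=iF(w).
\]
We also use that the gradient of $\Gamma$ at $w$ is $(2\theta+i)\cW+O(|h|)$. After an integration by parts, the source terms are evaluated as in Lemma \ref{global}. Put
\begin{align*}
A&=a\overline{v_0(z)}=\tfrac i2e^ta\big(1+\tfrac i8|z|^2\big)+O(\eta^3),\\
A'&=\re\big(a\overline{\nabla v_0(z)}\big)=-\tfrac18e^{2t}z+O(\eta^2).
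\end{align*}
With \eqref{vir} and \eqref{bad} we obtain
\begin{gather*}
\dot{\mathsf m}=4\im A+O(\eta^2),\quad\dot{\mathsf x}=2\mathsf p+4z\im A+O(\eta^2),\quad\dot{\mathsf p}=4A'+O_R(\eta^2),\\
\dot{\mathsf v}=D+2\re A+4\theta\im A+2z\cdot A'+O(\eR^2)+o_\epsilon .
\end{gather*}
Here $D=(2\pi^2M)^{-1}\int\chi B(w)$ satisfies $0\le D\lesssim\eta^2$ by \eqref{Bbound}.

\emph{Modulus and position}. The first equation gives $\frac d{dt}\sqrt{\mathsf m}=e^t+O(\eta^2)$. Hence $||a|-e^t|\le2\eta$. Let $\zeta=e^{-t}\mathsf x=e^tz+O(\eta^2)$ and $\zeta_1=\zeta+2e^{-t}\mathsf p$. The next two equations read $\dot\zeta=\zeta_1+O(\eta^2)$ and $\dot\zeta_1=O_R(\eta^2)$. Therefore
\begin{equation}\label{pos4}
e^t|z|+e^{-t}|\mathsf p|\le C(1+t)\eta .
\end{equation}

\emph{Phase}. Put $\beta=\mathsf v/\sqrt{\mathsf m}$. By \eqref{stat4},
\[
\beta=\im a+\tfrac12e^{-t}z\cdot\mathsf p+O(R^2\eta^2).
\]
Since $\theta\re a=\im a+O(\eta^3)$, the equation for $\mathsf v$ becomes
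\begin{equation}\label{phase4}
\sqrt{\mathsf m}\,\dot\beta=D-\tfrac12z\cdot\mathsf p-\tfrac38e^{2t}|z|^2+O(\eR^2+R^2\eta^2).
\end{equation}
In particular $\dot\beta=O(\eta^2)$, so $|\im a|\le2\eta$.

\emph{Energy}. Let $H=(2\pi^2M)^{-1}\cE-2e^t\beta$ and
\[
\mathsf r=-4\re A-2e^t\beta=\tfrac14e^{2t}|z|^2-z\cdot\mathsf p+O(R^2\eta^2).
\]
By \eqref{E1} and \eqref{E2},
\[
H=(2\pi^2M)^{-1}Q(h)+\mathsf r+o_\epsilon,\qquad\dot H=\mathsf r-2e^t\dot\beta+o_\epsilon .
\]
Using \eqref{pos4}, \eqref{phase4} and $D\ge0$ we get
\[
\dot H\le C(1+t)^2\eta^2+O(\eR^2+R^2\eta^2).
\]
Choose $R$ as in \eqref{pigeon}, with $n$ large in terms of $S$. Then $Q(h)\le CM(1+t)^3\eta^2$. Together with \eqref{coer} this proves \eqref{C1} for $d=4$.

\subsection{Dimension $d=3$}
Now the tail of the bubble interacts with the wave at leading order. Put $a_0=e^t$ and
\[
G=\frac a{|y-z|},\qquad G_0=\frac{a_0}r,\qquad G_1=\frac{a-a_0}r-a_0z\cdot\nabla\frac1r .
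\]
Then $\cW=G+o_\epsilon$ in $L^2$, and smoothly away from $z$. On $\{r\ge R\}$ we have $G-G_0=G_1+O_R(\eta^2)$. By Newton's theorem,
\begin{equation}\label{newton}
\text{the spherical mean of }G\text{ equals }a/\max(r,|z|).
\end{equation}
We have $v_0=a_0\sinh(\mu r)/r$. Define
\[
w_0=G_0+f_0=a_0\frac{e^{-\mu r}}r,\quad e_0=f_0+v_0,\quad U=G_0+e_0=a_0\frac{\cosh\mu r}r .
\]
These functions satisfy
\begin{equation}\label{ref}
\Delta f_0=-iw_0,\qquad\Delta e_0=-iU,\qquad e_0=-\tfrac i2a_0r+O(r^3).
\end{equation}
The function $e:=u-\cW$ equals $e_0+h+o_\epsilon$ in $H^1(B_1)$. Also $w-w_0=G-G_0+h+o_\epsilon$ in $L^2$, and \eqref{weak} becomes
\begin{equation}\label{weak2}
\tfrac d{dt}\ip{i\Psi}{w-w_0}=-\ip{\nabla\Psi}{\nabla h}+o_\epsilon .
\end{equation}

Let $\mathcal K$ be the real span of
\[
\phi_1=\frac1r,\qquad\phi_2=\frac ir,\qquad\phi_{2+k}=R\,\partial_k\frac1r\quad(k=1,2,3),
\]
and write $G_1=\sum s_k\phi_k$. Take test functions supported in $\{R<r<2R\}$ and dual to the $\phi_k$, obtained by rescaling those for $R=1$. Let $\tilde s_k$ be their pairings with $w-w_0$. By \eqref{weak2},
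\begin{equation}\label{stilde}
|\tilde s_k-s_k|\le CR^{\frac12}\eR+o(\eta),\qquad\big|\tfrac d{dt}\tilde s_k\big|\le CR^{-\frac32}\eR+o_\epsilon .
\end{equation}
For $R=\frac14$ this gives
\[
|a-a_0|+|az|\le C\eta+C(1+t)\sup_{[0,t]}\|\nabla h\|_{L^2}.
\]
In view of \eqref{coer} and $Q(h(0))\le\eta^2$, the estimate \eqref{C1} is therefore reduced to
\begin{equation}\label{goal}
[Q(h)]\le\eta^2 .
\end{equation}

Let $\Dc$ denote the Laplacian taken away from the poles. Call $\Psi$ \emph{admissible} if it is supported in $B_1$, smooth away from $0$, and equal to an element of $\mathcal K$ near $0$. For such $\Psi$ put
\[
\cN_\Psi(t)=\ip{i\Psi}{G_1+h}-\int_0^t\ip{\Dc\Psi}h\,dt',
\]
where $\ip{i\Psi}{G_1}$ is a principal value. This quantity measures the failure of \eqref{weak2} for singular test functions. Let $\psi=\chi_{1/4}/r$ and $\cN=\cN_\psi$. In $\cN$ the dipole part of $G_1$ drops out, so $G_1+h$ may be replaced by
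\[
h_*:=\frac{a-a_0}r+h .
\]

\begin{Lemma}\label{energy3}
We have $[Q(h)]=-2\int a_0\dot\cN\,dt+o(\eta^2)$.
\end{Lemma}

\begin{proof}
Put $Z=4\pi\re(a\overline{v_0(z)})$ and
\[
Z_0=4\pi a_0\re v_0(0)=2\sqrt2\,\pi e^{2t}=\|\nabla f_0\|_{L^2}^2 .
\]
Since $f_0$ is bounded, its contribution to the potential part of $Q$ is $o_\epsilon$. So \eqref{E1} and \eqref{ref} give
\[
Q(h)=\cE+2Z-2\ip{iw_0}h-Z_0+o_\epsilon .
\]
Let $w_1=w_0-a_0\psi$, which is Lipschitz, and set $\mathcal P=a_0\ip{i\psi}{h_*}+\ip{iw_1}{w-w_0}$. By \eqref{weak2} and $\Dc w_0=-iw_0$,
\[
\dot{\mathcal P}=\mathcal P-\ip{iw_0}h+a_0\dot\cN+o_\epsilon .
\]
On the other hand,
\[
\mathcal P-\ip{iw_0}h=\Big\langle iw_0,\frac{a-a_0}r\Big\rangle+\Big\langle iw_1,G-\frac ar\Big\rangle+o_\epsilon .
\]
The first term equals $-4\pi\re((a-a_0)\overline{v_0(0)})$. By \eqref{newton}, the second only involves the region $r\le|z|$, where $iw_1=\Delta v_0+O(r)$. It therefore equals $-4\pi\re\big(a\,\overline{v_0(z)-v_0(0)}\big)+O(\eta^3)$. Thus
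\[
\mathcal P-\ip{iw_0}h=Z_0-Z+O(\eta^3),
\]
and so $Q(h)=\cE-2\mathcal P+Z_0+O(\eta^3)$. By \eqref{E2}, the derivative of $\cE-2\mathcal P+Z_0$ is $-2a_0\dot\cN+O(\eta^3)$.
\end{proof}

To estimate $\cN$ we expand the local laws for mass, momentum and virial. Consider the real linear operators
\begin{gather*}
\cA_0\phi=-i\chi\phi,\qquad\cA_k\phi=-\chi\partial_k\phi-\tfrac12(\partial_k\chi)\phi\quad(k=1,2,3),\\
\cA\phi=-\chi y\cdot\nabla\phi-\tfrac12\dv(\chi y)\phi+\chi\bar\phi .
\end{gather*}
If $\cB$ is one of them, then $i\cB$ is symmetric. The form $I_\cB(u)=\frac12\ip{i\cB u}u$ equals, respectively,
\[
\tfrac12\int\chi|u|^2,\qquad\tfrac12\int\chi j_k(u),\qquad\int\chi\big(\tfrac12y\cdot j(u)+\Gamma_0(u)\big).
\]
The form $\cT_\cB(\phi)=\ip{\cB\phi}{\Delta\phi}$ extends continuously to $H^1$. For $\cA_0,\dots,\cA_3$ it is an integral over the annulus $\{R\le r\le2R\}$. For $\cA$ we have
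\[
\cT_\cA(\phi)=2\int\chi|\nabla\phi^{(2)}|^2+\cT^{\rm an}(\phi),
\]
where $\cT^{\rm an}$ is the second line of \eqref{vir} with $J_0$ in place of $J$. The forms $\cT_{\cA_0}$, $R\cT_{\cA_k}$ and $\cT^{\rm an}$ are bounded by $C\int(|\nabla\phi|^2+|\phi|^2/r^2)$, taken over the annulus. We write
\[
\cT_\cB(\phi,\phi')=\ip{\cB\phi}{\Delta\phi'}+\ip{\cB\phi'}{\Delta\phi}
\]
for the cross term, and similarly for $\cT^{\rm an}$. Note that $\Dc\cB G$ is supported in the annulus.

\begin{Lemma}\label{laws}
For each of the five operators $\cB$,
\begin{equation*}
\begin{split}
[I_\cB(u)-I_\cB(U)]=\int\Big(&\ip{\Dc\cB G}h+\ip{\Dc\cB(G-G_0)}{e_0}\\
&+\cT_\cB(e_0,h)+D_\cB\Big)dt+o(\eta^2),
\end{split}
\end{equation*}
where $D_\cB=O_R(\eta^2)$ and $D_\cA\ge-C\eR^2$.
\end{Lemma}

\begin{proof}
\underline{Step 1}. \emph{The reference solution.} We claim
\begin{equation}\label{Ulaw}
\tfrac d{dt}I_\cB(U)=\ip{\Dc\cB G_0}{e_0}+\cT_\cB(e_0).
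\end{equation}
For $\cA_1,\cA_2,\cA_3$ both sides vanish by parity. For $\cA_0$ and $\cA$ we use $e_0(0)=0$. The right side is then $\ip{\cB U}{\Delta e_0}=2I_\cB(U)$, and \eqref{Ulaw} follows from $\partial_tU=U$.

\underline{Step 2}. \emph{Mass and momentum.} The local conservation laws give $\frac d{dt}I_\cB(u)=\cT_\cB(G+e)+o_\epsilon$. Applied to the stationary solution $\cW$, they show $\cT_\cB(G)=0$. If $\phi$ is smooth and vanishes near $z$, then $\cT_\cB(G,\phi)=\ip{\Dc\cB G}\phi$, because $G$ is harmonic on the support of $\phi$. Both sides only depend on the values of $\phi$ in the annulus, so this holds for $\phi=e$. Subtracting \eqref{Ulaw} gives the claim with $D_\cB=\cT_\cB(h)$.

\underline{Step 3}. \emph{The virial.} Near the bubble we replace $\Gamma_0$ by $\Gamma$. Take a radial cut-off $0\le\chi_*\le1$ with $\chi_*=1$ for $r\le\eta^{4/5}$, $\chi_*=0$ for $r\ge\eta^{3/4}$, and $|\nabla\chi_*|\le C/(r|\log\eta|)$. By \eqref{ref} and Hardy's inequality,
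\begin{equation}\label{core}
\int_{r\le\eta^{3/4}}\Big(|\nabla e|^2+\frac{|e|^2}{r^2}+\frac{|e|^2}{|y-z|^2}\Big)\lesssim\eta^2,\qquad\int\chi_*|\nabla e_0|^2\lesssim\eta^{\frac94}.
\end{equation}
Let $\tilde I=I_\cA(u)+\int\chi_*(\Gamma-\Gamma_0)(u)$. Since $\varphi-\varphi_0$ vanishes to third order at $0$, we have $|(\Gamma-\Gamma_0)(u)|\lesssim\eta^3|\cW|^2+|e|^2$. Hence $\tilde I=I_\cA(u)+o(\eta^2)$. By Lemma \ref{virial} and \eqref{bad},
\begin{equation}\label{tildeI}
\begin{split}
\frac{d\tilde I}{dt}={}&\int\chi_*B(u)+2\int(\chi-\chi_*)|\nabla u^{(2)}|^2+\cT^{\rm an}(u)\\
&-\int\nabla\chi_*\cdot(J-J_0)(u)+o_\epsilon .
\end{split}
\end{equation}

On the support of $\nabla\chi_*$ we have $|y-z|\sim r$. We claim that there
\begin{equation}\label{flux}
\begin{split}
(J-J_0)(u)={}&2\big(\cW^{(2)}+2e^{(2)}\big)\nabla\cW^{(2)}\\
&+O\Big(\Big(\frac{\eta^2}r+|e|\Big)\Big(|\nabla e|+\frac{|e|}r\Big)\Big).
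\end{split}
\end{equation}
Where $|e|\gtrsim|\cW|$, every term is bounded by the error. Where $|e|\ll|\cW|$, the phase of $u$ satisfies $|\vartheta|\lesssim\eta+|e|/|\cW|$, and $\varphi'-\varphi_0'=2\sin^2\vartheta$. Hence
\[
J-J_0=2(u^{(2)})^2\nabla\log|u|+O(|\vartheta|^3|j(u)|).
\]
Now \eqref{flux} follows from \eqref{jbound}, the identity $\cW^{(2)}\nabla\log|\cW|=\nabla\cW^{(2)}$, and the bound $|\nabla\log|u/\cW||\lesssim(|\nabla e|+|e|/r)/|\cW|$.

By \eqref{core}, the error in \eqref{flux} contributes $O(\eta^2/|\log\eta|)$ to \eqref{tildeI}. Since $G$ is harmonic on the support of $\chi-\chi_*$,
\begin{align*}
\int(\chi-\chi_*)|\nabla u^{(2)}|^2={}&\int(\chi-\chi_*)|\nabla e^{(2)}|^2\\
&-\int\big(G^{(2)}+2e^{(2)}\big)\nabla(\chi-\chi_*)\cdot\nabla G^{(2)}+o_\epsilon .
\end{align*}
The part with $\nabla\chi_*$ cancels the main term of \eqref{flux}. For the part with $\nabla\chi$ we use
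\begin{align*}
\cT^{\rm an}(G)&=2\int G^{(2)}\nabla\chi\cdot\nabla G^{(2)},\\
\cT^{\rm an}(G,e)&=4\int e^{(2)}\nabla\chi\cdot\nabla G^{(2)}+\ip{\Dc\cA G}e .
\end{align*}
The first identity is \eqref{vir} for the stationary solution $\cW$ in the limit $\delta\to0$, since $B(\cW)=0$ and $(J-J_0)(\cW)=2\cW^{(2)}\nabla\cW^{(2)}$. The second follows as in Step 2.

Altogether, using \eqref{core} once more,
\[
\frac{d\tilde I}{dt}=\ip{\Dc\cA G}e+\cT_\cA(e)+\int\chi_*\big(B(u)-2|\nabla h^{(2)}|^2\big)+o(\eta^2).
\]
Subtracting \eqref{Ulaw} gives the claim with
\[
D_\cA=\cT^{\rm an}(h)+2\int(\chi-\chi_*)|\nabla h^{(2)}|^2+\int\chi_*B(u).
\]
The two bounds on $D_\cA$ follow from \eqref{Bbound} and \eqref{core}.
\end{proof}

We use Lemma \ref{laws} twice. To first order, it shows that \eqref{weak2} extends to admissible test functions.

\begin{Lemma}\label{linear}
If $\Psi$ is admissible, then $[\cN_\Psi]=o(\eta)$.
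\end{Lemma}

\begin{proof}
If $\Psi$ vanishes near $0$, this follows from \eqref{weak2}. So, up to $o(\eta)$, the increment $[\cN_\Psi]$ only depends on the germ of $\Psi$ at $0$. The germs of the five functions $\Psi=\cB(1/r)$ are $-i/r$, $-\partial_k(1/r)$ and $1/(2r)$. They span $\mathcal K$ and do not depend on $R$. It therefore suffices to prove $[\cN_\Psi]=O(R^{1/2}\eta)+o(\eta)$ for these functions and every $R$.

By parity and Hardy's inequality, $\ip{i\Psi}{G_1+h}=O(R^{1/2}\eta)$. We next bound the terms of Lemma \ref{laws}. Write
\begin{equation}\label{polar}
I_\cB(u)=I_\cB(\cW)+\ip\cW{i\cB e}+I_\cB(e),
\end{equation}
and likewise for $U$. On $B_{2R}$ we have $|\cB\phi|\lesssim|\nabla\phi|+|\phi|/R$, $\|\cW\|_{L^2}\lesssim R^{1/2}$ and $\|G-G_0\|_{L^1}\lesssim R\eta$. Also $\int\chi|y-z|^{-2}dy$ is a smooth even function of $z$ of size $O(R)$. Hence
\[
I_\cB(u)-I_\cB(U)=O(R^{\frac12}\eta)+o(\eta).
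\]
By \eqref{ref}, $\cT_\cB(e_0,h)=O(R^{1/2}\eta)$. Finally $\ip{\Dc\cB G_1}{e_0}=O(R\eta)$. Indeed, for $\cA_0$ and $\cA$ only the monopole part of $G_1$ contributes. For $\cA_1,\cA_2,\cA_3$ only the dipole part contributes; it is real, and $\re e_0=O(r^3)$.

Lemma \ref{laws} thus gives $\int a_0\ip{\Dc\Psi}h\,dt=O(R^{1/2}\eta)+o(\eta)$ on every subinterval. An integration by parts in time removes the factor $a_0$.
\end{proof}

This allows us to control the coupling between the parameters and $h$. Pointwise in time this coupling is large when $R$ is small, but it is almost a total derivative.

\begin{Lemma}\label{bilinear}
We have
\[
\Big|\int\ip{\Dc\cA G_1}h\,dt\Big|\lesssim R^{\frac12}\eta^2+\int\eR^2\,dt+o(\eta^2).
\]
\end{Lemma}

\begin{proof}
Near $0$, the function $\Psi_k=\cA\phi_k$ is a real multiple of $\phi_k$. So $\Psi_k$ is admissible. We have $|\Psi_k|\lesssim R/r^2$ and $|\ip{\Dc\Psi_k}h|\lesssim R^{-1/2}\eR$. Put $\beta_k=\ip{i\Psi_k}{G_1+h}$ and $\Gamma_{kl}=\ip{i\cA\phi_k}{\phi_l}$.

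The matrix $\Gamma_{kl}$ is symmetric and of size $O(R)$. By parity and reality, its entries vanish unless $\{k,l\}=\{1,2\}$. By \eqref{stilde} and the Cauchy--Schwarz inequality,
\[
\beta_k=\sum_l\Gamma_{kl}\tilde s_l+O(R^{\frac32}\eR)+o(\eta).
\]
We use \eqref{stilde}, then Lemma \ref{linear} and an integration by parts. Up to errors $O(\int\eR^2dt)+o(\eta^2)$,
\begin{align*}
\sum_k\int s_k\ip{\Dc\Psi_k}h\,dt&=\sum_k\int\tilde s_k\dot\beta_k\,dt\\
&=\Big[\sum_k\tilde s_k\beta_k-\frac12\sum_{k,l}\Gamma_{kl}\tilde s_k\tilde s_l\Big].
\end{align*}
We have $\tilde s_1,\tilde s_2=O(\eta)$ and $\tilde s_3,\tilde s_4,\tilde s_5=O(\eta/R)$. So the last expression is $O(R^{1/2}\eta^2)+o(\eta^2)$.
\end{proof}

\begin{proof}[Proof of \eqref{goal}]
We now use Lemma \ref{laws} for $\cB=\cA$ to second order. Let $\Psi=\cA U$. This function is radial and $\partial_t\Psi=\Psi$. The difference $\Psi-\frac12a_0\psi$ is Lipschitz and $O(r)$ near $0$. Applying \eqref{weak2} and \eqref{newton} to this difference gives
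\begin{equation}\label{lin1}
[\ip{i\Psi}{h_*}]=\int\Big(\ip{i\Psi}{h_*}+\ip{\Dc\Psi}h+\tfrac12a_0\dot\cN\Big)dt+o(\eta^2).
\end{equation}

Consider first the left side of the identity in Lemma \ref{laws}. We compare $u$ with $U+h_*=a/r+e_0+h$, using \eqref{polar}. There are three differences. The first is
\[
I_\cA(\cW)-I_\cA(a/r)=a^{(1)}a^{(2)}\int\chi\big(|y-z|^{-2}-r^{-2}\big)+o_\epsilon=O_R(\eta^3).
\]
The second is $\ip{G-a/r}{i\cA e_0}=O(\eta^3)$, by \eqref{newton}. The third is
\[
|\ip{G-a/r}{i\cA h}|\lesssim\int_{B_{2R}}\frac{|z|}{|y-z|}\Big(|\nabla h|+\frac{|h|}r\Big)\lesssim R^{\frac12}\eta^2 .
\]
Since also $I_\cA(h_*)=O(R\eta^2)$, we obtain
\begin{equation}\label{lin2}
I_\cA(u)-I_\cA(U)=\ip{i\Psi}{h_*}+O(R^{\frac12}\eta^2)+o(\eta^2).
\end{equation}

On the right side, $\ip{\Dc\cA G}h=\ip{\Dc\cA(G_0+G_1)}h+o(\eta^2)$. In the pairing with the radial function $e_0$ we may replace $G$ by $a/r$. Since $e_0(0)=0$ and $\Delta e_0=-iU$, the linear terms add up to
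\begin{equation}\label{lin3}
\begin{split}
&\ip{\Dc\cA G_0}h+\Big\langle\cA\frac{a-a_0}r,\Delta e_0\Big\rangle+\ip{\Delta\cA e_0}h+\ip{\cA h}{\Delta e_0}\\
&\qquad=\ip{\Dc\Psi}h+\ip{\cA h_*}{-iU}=\ip{\Dc\Psi}h+\ip{i\Psi}{h_*}.
\end{split}
\end{equation}
Insert \eqref{lin2} and \eqref{lin3} into Lemma \ref{laws} and compare with \eqref{lin1}. All linear terms cancel, and
\[
\frac12\int a_0\dot\cN\,dt=\int\big(\ip{\Dc\cA G_1}h+D_\cA\big)dt+O(R^{\frac12}\eta^2)+o(\eta^2).
\]
By Lemma \ref{energy3}, Lemma \ref{bilinear} and the bound $D_\cA\ge-C\eR^2$,
\[
[Q(h)]\le O\Big(R^{\frac12}\eta^2+\int\eR^2\,dt\Big)+o(\eta^2).
\]
Choose $R$ as in \eqref{pigeon} with $n$ large in terms of $S$, then $\eta$ small, and then $\epsilon$ small. This proves \eqref{goal} and completes the proof of Proposition \ref{trap}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGHH} S. Albeverio, F. Gesztesy, R. H{\o}egh-Krohn and H. Holden, \emph{Solvable models in quantum mechanics}, Springer, 1988.

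\bibitem{AH} J. Avron and I. Herbst, \emph{Spectral and scattering theory of Schr\"odinger operators related to the Stark effect}, Comm. Math. Phys. 52 (1977), 239--254.

\bibitem{BB} M. Berry and N. Balazs, \emph{Nonspreading wave packets}, Amer. J. Phys. 47 (1979), 264--267.

\bibitem{BE} G. Bianchi and H. Egnell, \emph{A note on the Sobolev inequality}, J. Funct. Anal. 100 (1991), 18--24.

\bibitem{CHM} T. Cazenave, Z. Han and Y. Martel, \emph{Blowup on an arbitrary compact set for a Schr\"odinger equation with nonlinear source term}, arXiv:1906.02983.

\bibitem{CW} T. Cazenave and F. Weissler, \emph{The Cauchy problem for the critical nonlinear Schr\"odinger equation in $H^s$}, Nonlinear Anal. 14 (1990), 807--836.

\bibitem{CH} P.-H. Chung and D. Han, \emph{Threshold scattering for the three-dimensional focusing energy-critical nonlinear Schr\"odinger equation}, arXiv:2610.10658.

\bibitem{CMM} R. C\^ote, Y. Martel and F. Merle, \emph{Construction of multi-soliton solutions for the $L^2$-supercritical gKdV and NLS equations}, Rev. Mat. Iberoam. 27 (2011), 273--302.

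\bibitem{Do} B. Dodson, \emph{Global well-posedness and scattering for the focusing, cubic Schr\"odinger equation in dimension $d=4$}, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019), 139--180.

\bibitem{DJKM} T. Duyckaerts, H. Jia, C. Kenig and F. Merle, \emph{Soliton resolution along a sequence of times for the focusing energy critical wave equation}, Geom. Funct. Anal. 27 (2017), 798--862.

\bibitem{DKM} T. Duyckaerts, C. Kenig and F. Merle, \emph{Universality of blow-up profile for small radial type II blow-up solutions of the energy-critical wave equation}, J. Eur. Math. Soc. 13 (2011), 533--599.

\bibitem{DM} T. Duyckaerts and F. Merle, \emph{Dynamic of threshold solutions for energy-critical NLS}, Geom. Funct. Anal. 18 (2009), 1787--1840.

\bibitem{HR} J. Holmer and S. Roudenko, \emph{Blow-up solutions on a sphere for the 3D quintic NLS in the energy space}, Anal. PDE 5 (2012), 475--512.

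\bibitem{J1} J. Jendrej, \emph{Construction of type II blow-up solutions for the energy-critical wave equation in dimension 5}, J. Funct. Anal. 272 (2017), 866--917.

\bibitem{J2} J. Jendrej, \emph{Construction of two-bubble solutions for the energy-critical NLS}, Anal. PDE 10 (2017), 1923--1959.

\bibitem{JLR} J. Jendrej, A. Lawrie and C. Rodriguez, \emph{Dynamics of bubbling wave maps with prescribed radiation}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022), 1135--1198.

\bibitem{JLX} J. Jendrej, X. Li and G. Xu, \emph{Construction of two-bubble solutions for the energy-critical NLS in dimension 6}, arXiv:2608.16186.

\bibitem{KM} C. Kenig and F. Merle, \emph{Global well-posedness, scattering and blow-up for the energy-critical, focusing, non-linear Schr\"odinger equation in the radial case}, Invent. Math. 166 (2006), 645--675.

\bibitem{KV} R. Killip and M. Visan, \emph{The focusing energy-critical nonlinear Schr\"odinger equation in dimensions five and higher}, Amer. J. Math. 132 (2010), 361--424.

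\bibitem{K1} T. Kim, \emph{Smooth radial quantized Type II blow-up for the three-dimensional energy-critical nonlinear Schr\"odinger equation}, arXiv:2610.26127.

\bibitem{K2} T. Kim, \emph{Absence of non-threshold embedded eigenvalues for nonlinear Schr\"odinger equations}, arXiv:2610.26111.

\bibitem{KS} J. Krieger and T. Schmid, \emph{Finite time blow up for the energy critical Zakharov system I, II}, preprints, 2024.

\bibitem{Mass} \emph{Mass decomposition at finite-time blow-up for the focusing mass-critical nonlinear Schr\"odinger equation}, preprint, arXiv:2612.14629.

\bibitem{Me} F. Merle, \emph{Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity}, Comm. Math. Phys. 129 (1990), 223--240.

\bibitem{MR} F. Merle and P. Rapha\"el, \emph{Profiles and quantization of the blow up mass for critical nonlinear Schr\"odinger equation}, Comm. Math. Phys. 253 (2005), 675--704.

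\bibitem{NR} K. Nakanishi and T. Roy, \emph{Global dynamics above the ground state for the energy-critical Schr\"odinger equation with radial data}, Commun. Pure Appl. Anal. 15 (2016), 2023--2058.

\bibitem{OP} C. Ortoleva and G. Perelman, \emph{Nondispersive vanishing and blow up at infinity for the energy critical nonlinear Schr\"odinger equation in $\R^3$}, St. Petersburg Math. J. 25 (2014), 271--294.

\bibitem{RS1} P. Rapha\"el and J. Szeftel, \emph{Standing ring blow up solutions to the $N$-dimensional quintic nonlinear Schr\"odinger equation}, Comm. Math. Phys. 290 (2009), 973--996.

\bibitem{RS2} P. Rapha\"el and J. Szeftel, \emph{Existence and uniqueness of minimal blow-up solutions to an inhomogeneous mass critical NLS}, J. Amer. Math. Soc. 24 (2011), 471--546.

\bibitem{Ro} L. Rodino, \emph{Linear partial differential operators in Gevrey spaces}, World Scientific, 1993.

\bibitem{S} T. Schmid, \emph{Blow up dynamics for the 3D energy-critical nonlinear Schr\"odinger equation}, arXiv:2308.01883.

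\bibitem{SZ} Q. Su and Z. Zhao, \emph{Scattering below the ground state for the three-dimensional focusing energy-critical NLS}, arXiv:2609.30228.

\end{thebibliography}

\end{document}
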